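\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sw}{\mathsf w}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sy}{\mathsf y}
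\newcommand{\sfs}{\mathsf s}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the collapse of unstable nonrotating stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that unstable gaseous stars can collapse from arbitrarily small smooth perturbations. Consider the three-dimensional Euler--Poisson system with a physical-vacuum boundary and a pressure that behaves like $\rho^\gamma$ at high density, where $4/5<\gamma<6/5$. Asymptotically isothermal gases are included. For every nonrotating star of large central density we construct a classical radial solution that converges exponentially to the star as $t\to-\infty$ and whose central density blows up like $|t|^{-2}$ as $t\uparrow0$. The size of the contracting core obeys a nonlinear equation with a time derivative of imaginary order. The same equation is the boundary relation of a heat equation, and we solve it globally by Sturm's oscillation theory. The resulting orbit is transferred to the quasilinear free-boundary problem by a gluing argument.
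\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model, equilibria, and the high-density regime}
The density $\rho\ge0$, velocity $\mathbf v$ and gravitational potential $V$ of a barotropic star satisfy the Euler--Poisson system
\begin{equation}\label{EP}
\begin{gathered}
\rho_t+\nabla\cdot(\rho\mathbf v)=0,\qquad
\rho(\mathbf v_t+\mathbf v\cdot\nabla\mathbf v)+\nabla P(\rho)=-\rho\nabla V,\\
\Delta V=4\pi\rho\quad\text{in }\R^3,\qquad V\to0\quad\text{at infinity}.
\end{gathered}
\end{equation}
Throughout, $P\in C^\infty(0,\infty)$, $P'>0$ and $P(0+)=0$. We suppose that there are $C_0,C_\infty>0$ and exponents
\begin{equation}\label{exponents}
4/3<\gamma_0<2,\qquad 4/5<\gamma<6/5
\end{equation}
such that, for every $j\ge0$,
\begin{equation}\label{pressure}
\begin{aligned}
(\rho\pa_\rho)^j\bigl(\rho^{1-\gamma_0}P'(\rho)-C_0\bigr)&\to0\quad(\rho\to0),\\
(\rho\pa_\rho)^j\bigl(\rho^{1-\gamma}P'(\rho)-C_\infty\bigr)&\to0\quad(\rho\to\infty).
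\end{aligned}
\end{equation}
No rate of convergence is required. An example is $P=\rho^{5/3}(1+\rho)^{\gamma-5/3}$.

For each $\mu>0$ there is a radial equilibrium $(\rho_\mu,0)$ with $\rho_\mu(0)=\mu$, supported in a ball $S_\mu=B(0,R_\mu)$. It is called a \emph{nonrotating star}. The number $n^u(\mu)$ of its growing radial modes is given by the turning-point principle of Lin and Zeng \cite{LZ}. Since $\gamma_0>4/3$, stars of small central density are stable. For asymptotically polytropic laws with $1<\gamma<6/5$, the mass--radius curve ends in a spiral \cite{HU}, along which $n^u(\mu)\to\infty$ \cite{LZ}. This paper concerns the dense end of the family.

\subsection{Context and main results}
The usual physical interpretation of radial instability is that the star either expands or collapses. Rigorous results have mostly concerned the first stage of the motion. Jang \cite{J1,J2} proved nonlinear instability of the Lane--Emden stars with exponents in $[6/5,4/3)$. Lin and Wu \cite{LW} obtained two escape criteria for general pressure laws, conditional on existence of the solution. For analytic pressure laws, Chen and Lin \cite{CL2} constructed the local unstable manifold. Beyond a small neighborhood of the star, Cheng, Cheng and Lin \cite{CCL} found expanding solutions with data arbitrarily close to unstable Lane--Emden stars. Lin and Wu point out that no corresponding construction of collapse is known for those stars.

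Many collapsing solutions of \eqref{EP} are known. They include the self-similar solutions of Larson--Penston, Yahil and Hunter type \cite{GHJ1,GHJS,S1,S2}, the perturbations of the Larson--Penston solution \cite{GHJS2}, dust-like collapse \cite{GHJ2}, and collapsing white dwarfs above the Chandrasekhar mass \cite{CL1}. These works do not produce data converging to a fixed compactly supported equilibrium. The homologous solutions for $P=\rho^{4/3}$ \cite{GW} do, but they rest on an exact scaling symmetry, and that equilibrium has no growing mode.

\subsubsection*{Collapse along the unstable manifold}
Our main result is Theorem~\ref{main}. Under \eqref{exponents}--\eqref{pressure}, every star of sufficiently large central density is the limit as $t\to-\infty$ of a classical radial solution with
\[
\rho(t,\mathbf x)\asymp\bigl(|t|+|\mathbf x|^{1/(2-\gamma)}\bigr)^{-2}\qquad\text{near }(t,\mathbf x)=(0,0).
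\]
The convergence is exponential, with derivatives of every order. No shock forms before the collapse. In particular, a \emph{fixed} star has arbitrarily small smooth perturbations, with the same mass and energy, that collapse in finite time. To our knowledge this is the first proof that the exponential instability of an inviscid barotropic star can end in collapse. The theorem does not cover the pure Lane--Emden stars with exponents in $(6/5,4/3)$, for which the question remains open.

\subsubsection*{Comparison with Sandine}
Sandine \cite{S1,S2} constructed self-similar solutions of the type found by Hunter \cite{Hu}. He matched a nearly static core to a small perturbation of the singular static solution. We borrow this geometry, and our solution has the same structure near the singular point. A self-similar profile is found from ordinary differential equations and finitely many matching conditions. Here the matching condition is an equation for a function of time, which must describe the whole passage from rest to collapse. That equation has no small parameter.

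\subsubsection*{Key analytical ingredients}
The first ingredient is a reduction. Let $\ell(t)$ measure the size of the core. Requiring the core to emit only outgoing sound gives
\begin{equation}\label{core}
\Im\Bigl(c\,\pa_t^{i\nu}\bigl(\ell^{\sigma+i\nu}-1\bigr)\Bigr)=0,
\end{equation}
where $c\in\mathbb C$ and $\sigma,\nu>0$ depend on $\gamma$. Nonlocal modulation equations are familiar from parabolic gluing; see \cite{DPW}. Equation \eqref{core} has growing modes of arbitrarily large rate, so it cannot be treated as an initial value problem.

The second ingredient is that \eqref{core} is also the boundary relation of a \emph{heat} equation with an inverse-square potential. This makes available tools that the Euler--Poisson system lacks. We use solutions with constant zero number, as in \cite{BF,CLM}, together with logarithmic convexity and a monotonicity formula of Giga--Kohn type \cite{GK}. They yield a decreasing solution with $\ell(-\infty)=1$ and $\ell(t)\sim b_*|t|$ at $t=0$.

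Third, the linearization of \eqref{core} at this solution is surjective. The reason is that the growth rates also accumulate at zero. The argument resembles the approximation theorem of \cite{DSV}.

Finally, we invert the linearized Euler--Poisson operator on the whole time interval. The third ingredient handles bounded frequencies, and a hyperbolic parametrix handles the rest. A Nash--Moser iteration, a method applied to gaseous stars in \cite{Ma}, gives the exact solution.

\subsection{Organization of the paper}
Section~2 introduces the Lagrangian equation and describes dense stars. Section~3 solves \eqref{core}. The main results are stated in Section~4. Section~5 constructs the function spaces and an approximate solution. Section~6 proves the theorem using Proposition~\ref{linear}, whose proof occupies Section~7.

\subsection{Notation}
We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $z\in\mathbb C$, the operator $\pa_t^z$ is convolution with the distribution $t_+^{-z-1}/\Gamma(-z)$. It depends only on the past. These operators form a group on distributions that decay exponentially at $-\infty$, and
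\begin{equation}\label{frac}
\pa_t^ze^{\lambda t}=\lambda^ze^{\lambda t}\quad(\Re\lambda>0),\qquad
\pa_t^z|t|^p=\frac{\Gamma(z-p)}{\Gamma(-p)}|t|^{p-z}\quad(t<0,\ \Re p<\Re z).
\end{equation}
We write $I_z$ and $K_z$ for the modified Bessel functions. For a real function $f(y)$ we put
\[
W[f]=e^{i\nu y}\Bigl(f+\frac i\nu f_y\Bigr),\qquad \tr f=\lim_{y\to-\infty}W[f].
\]
Thus $\Re(\zeta e^{-i\nu y})$ has trace $\zeta$, and
\begin{equation}\label{W}
\pa_yW[f]=\frac i\nu e^{i\nu y}(f_{yy}+\nu^2f).
\end{equation}

\section{Lagrangian Formulation and the Structure of Dense Stars}

Let $r(t,m)=e^{u(t,m)}$ be the radius of the sphere that encloses the mass $m\in(0,M)$. For radial flows, \eqref{EP} becomes
\begin{equation}\label{F}
\cF(u):=\frac1r\Bigl(r_{tt}+4\pi r^2P(\rho)_m+\frac m{r^2}\Bigr)=0,\qquad\rho=\frac1{4\pi r^2r_m}.
\end{equation}
The sound speed in the mass variable is $N=4\pi r^2\rho\sqrt{P'(\rho)}$. Differentiation gives two forms of the linearization:
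\begin{align}
\cF'(u)\phi&=r^{-1}\bigl(\pa_t^2-\pa_mN^2\pa_m+q\bigr)(r\phi)\label{lin1}\\
&=r^{-2}\bigl((r^2\phi_t)_t-(r^2N^2\phi_m)_m\bigr)+(\cF'(u)1)\,\phi,\label{lin2}
\end{align}
where
\[
q=8\pi rP(\rho)_m-8\pi r^2\bigl(\rho P'(\rho)/r\bigr)_m-2m/r^3-\cF(u).
\]
For a static solution, the variables $a=4\pi r^3\rho/m$ and $b=m/(rP'(\rho))$ satisfy
\begin{equation}\label{Milne}
r\pa_ra=a(3-a-b),\qquad r\pa_rb=b\Bigl(a-1+\frac{\rho P''}{P'}\,b\Bigr).
\end{equation}

Consider first the pure power $P'(\rho)=\rho^{\gamma-1}$. Then \eqref{Milne} has the rest point $(\bar a,\bar b)=(4-3\gamma,2)/(2-\gamma)$, which corresponds to a singular static solution $u_\infty$. In its acoustic coordinate $x=\int_0^mdm/N_\infty$, the quantities $m$, $r_\infty$, $\rho_\infty$ are constant multiples of $x^{4-3\gamma}$, $x^{2-\gamma}$, $x^{-2}$. With respect to $\log x$, the eigenvalues at the rest point are $-\alpha$ and $-\bar\alpha$, where
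\begin{equation}\label{sigma}
\alpha=\sigma+i\nu,\qquad\sigma=\frac{6-5\gamma}2\in(0,1),\qquad\nu=\sqrt{7-5\gamma-\gamma^2/4}>0.
\end{equation}
Since $N_\infty r_\infty^2$ is a multiple of $x^{2\sigma+1}$, formula \eqref{lin2} gives
\begin{equation}\label{B}
\cF'(u_\infty)(x^{-\sigma}\varphi)=x^{-\sigma}\cB\varphi,\qquad
\cB=\pa_t^2-\pa_x^2-\frac1x\pa_x-\frac{\nu^2}{x^2}.
\end{equation}

The orbit of \eqref{Milne} with a regular center converges to $(\bar a,\bar b)$. For $1<\gamma<6/5$ this is classical \cite{Ch,JL}. For $\gamma\le1$ it follows from the Lyapunov function $a-\bar a\log a+b-\bar b\log b$, whose derivative is $-(a-\bar a)^2+(\gamma-1)(b-\bar b)^2$. The regular static solutions therefore have the form $u_\infty+Q(x/l)$ with $l>0$. Their central density is $\rho_1l^{-2}$ for a constant $\rho_1$. After a dilation of $Q$,
\begin{equation}\label{Q}
Q(z)=\begin{cases}A\Re z^{-\alpha}+O(z^{-2\sigma}),&z\to\infty,\\
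-\frac23\log z+\mathrm{const}+O(z^\beta),&z\to0,\end{cases}
\end{equation}
where $A>0$ and $\beta=\frac23(4-3\gamma)$. These expansions may be differentiated with $z\pa_z$.

Return to a general pressure law, and let $\e>0$ be small with $\e^{i\nu}=1$. We change the units of density, length and time, keeping the gravitational constant equal to one, so that
\begin{equation}\label{units}
\rho_\mu(0)=\rho_1\e^{-2},\qquad C_\infty=1.
\end{equation}
The letter $\mu$ still denotes the central density in the original units, and $u_\mu$ denotes the rescaled star. Let $\mu\to\infty$ with $\e$ fixed. Then $\rho^{1-\gamma}P'(\rho)\to1$, with all derivatives $\rho\pa_\rho$, uniformly for $\rho$ bounded below. Hence $u_\mu-u_\infty-Q(x/\e)\to0$ on bounded mass intervals, smoothly in $m^{2/3}$.

We always choose $\mu\ge\mu(\e)$ last. On $x\le2/\e$, the errors caused by the departure of $P$ from a pure power are then $O(\e^2)$, with any prescribed number of derivatives. They are absorbed in the other errors without further mention.

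Let $N_*$ be equal to $N_\infty$ for $x\le1$ and to the sound speed $N_\mu$ of the star for $x\ge2$, interpolated by $\chi$. From now on $x=\int_0^mdm/N_*$. It ranges over an interval $(0,x_*)$, and $x_*\to\infty$ as $\mu\to\infty$.

\begin{lemma}[The envelope]\label{envelope}
The following hold on $1\le x<x_*$, with constants independent of $\e$ and of $\mu\ge\mu(\e)$. One has
\[
\pa_xu_\mu\asymp\frac{x_*-x}{xx_*},\qquad\frac m{r_\mu^3}\asymp x^{-2}.
\]
The functions $u_\mu$, $\log\rho_\mu$, $\log N_*$ and $\log\pa_xu_\mu$ have bounded derivatives of every positive order with respect to $x(1-x/x_*)\pa_x$. On $x\ge x_*/2$,
\[
\frac{N_*(x)}{N_*(x_*/2)}\asymp(1-x/x_*)^{(\gamma_0+1)/(\gamma_0-1)}.
\]
\end{lemma}

\begin{proof}
The rest point of \eqref{Milne} is a sink. So the orbit of the star stays near it until the density, in the original units, falls to a large fixed value. In that range $\pa_xu_\mu\asymp\sqrt{P'}/r\asymp\sqrt\rho\asymp1/x$, and the assertions follow from \eqref{Milne} and \eqref{pressure}.

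At the fixed density, $(r,m)$ lies in a compact subset of $(0,\infty)^2$. Beyond it, the enthalpy $H=\int_0^\rho P'(s)s^{-1}ds$ satisfies
\[
H_r=-m/r^2\le-\tfrac{4\pi}3r\rho\le-crH^{1/(\gamma_0-1)}.
\]
Hence $H\le Cr^{-2(\gamma_0-1)/(2-\gamma_0)}$. Also $H(r)\ge m(r)/(2r)$ when $2r\le R_\mu$. Since $\gamma_0>4/3$, the radii $R_\mu$ are bounded. Thus $H\asymp R_\mu-r$ uniformly in this outer range, and \eqref{pressure} gives the rest.
\end{proof}

\section{A collapse mechanism for the core}

Suppose that the core is close to $u_\infty+Q(x/(\e\ell(t)))$, and write
\[
\theta=\log\ell,\qquad Z=\ell^\alpha.
\]
By \eqref{Q}, its tail is $A(\e/x)^\sigma\Re(Zx^{-i\nu})$. The outgoing solutions of $\cB\varphi=0$ are superpositions of $e^{\lambda t}K_{i\nu}(\lambda x)$, and
\begin{equation}\label{K}
K_z(x)=\tfrac12\Gamma(z)(x/2)^{-z}+\tfrac12\Gamma(-z)(x/2)^z+O(x^2),\qquad z\in i\R\setminus\{0\}.
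\end{equation}
Matching the two gives \eqref{core} with $c=2^{-i\nu}/\Gamma(i\nu)$. This derivation is only motivation. In this section we study \eqref{core} itself, for any $0<\sigma<1$, $\nu>0$ and $c\ne0$.

\begin{proposition}[The connecting orbit]\label{orbit}
Equation \eqref{core} has a smooth, strictly decreasing solution $\ell:(-\infty,0)\to(0,1)$ with the following properties. For some $\lambda_*>0$, the function $\theta$ and all its derivatives are $O(e^{\lambda_*t})$ as $t\to-\infty$. For some $b_*>0$ and every $j\ge0$,
\[
(t\pa_t)^j\bigl(\ell/|t|-b_*\bigr)\to0\qquad(t\uparrow0).
\]
\end{proposition}

For complex functions on $(-\infty,0)$ that vanish at $-\infty$, put
\[
\|\zeta\|_{\cT_\lambda^k}=\max_{1\le j\le k}\ \sup_{t<0}\ \ell^{j-\sigma}e^{-\lambda t}|\pa_t^j\zeta|.
\]
Splitting the convolution at distance $\ell(t)$ shows that $\pa_t^{i\nu}$ maps $\cT_\lambda^{k+1}$ to $\cT_\lambda^k$. Note that $Z-1\in\cT^k_{\lambda_*}$ for all $k$.

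\begin{proposition}[Surjectivity]\label{surj}
There are $\lambda_0\in(0,\lambda_*/2)$ and a real-linear map $\zeta\mapsto v$, with $v$ real valued, such that
\[
\Im\bigl(c\,\pa_t^{i\nu}(\alpha Zv-\zeta)\bigr)=0,\qquad
|(\ell\pa_t)^jv|\le C_je^{\lambda_0t}\|\zeta\|_{\cT^{j+3}_{\lambda_0}}\quad(j\ge0).
\]
\end{proposition}

\subsection{A parabolic extension}
Let $\xi=e^y$ and $\cA=e^{-y}(\pa_y^2+\nu^2)$. Norms and inner products in this subsection and the next are those of $L^2((0,\infty),d\xi)$. The operator $\cA$ is in the limit-circle case at $y=-\infty$ and in the limit-point case at $y=+\infty$. By \eqref{W}, real functions in its maximal domain satisfy
\begin{equation}\label{Green}
|\tr f|\le C(\|f\|+\|\cA f\|),\qquad
\langle f_1,\cA f_2\rangle-\langle\cA f_1,f_2\rangle=-\nu\Im\bigl(\overline{\tr f_1}\,\tr f_2\bigr).
\end{equation}
For $\theta\in\R$, let $\cA_\theta$ be the self-adjoint realization with $\tr f\in\R\,\alpha e^{i\nu\theta}$. By \eqref{K}, its positive spectrum consists of the simple eigenvalues $\Lambda e^{-\theta+k\pi/\nu}$, $k\in\mathbb Z$, for a fixed $\Lambda>0$. The normalized eigenfunctions are $e_\lambda=C\sqrt\lambda\,K_{2i\nu}(2\sqrt{\lambda\xi})$.

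\begin{lemma}\label{extension}
Let $h$ be a real solution of $h_t=\cA h$ for $t<0$. Suppose that $h$ and $h_t$ are locally square integrable in time with values in $L^2$, with exponential decay at $-\infty$. Then $\zeta=\tr h$ satisfies
\begin{equation}\label{rep}
h(t,\xi)=\frac{\xi^{i\nu}}{2\Gamma(2i\nu)}\int_0^\infty\zeta(t-\tau)\,\tau^{-1-2i\nu}e^{-\xi/\tau}d\tau,
\qquad\Im\frac{\pa_t^{i\nu}\zeta}{\Gamma(2i\nu)}=0.
\end{equation}
\end{lemma}

\begin{proof}
Apply Green's formula to $h$ and the heat kernel
\[
\tau^{-1}e^{-(\xi+\xi')/\tau}I_{2i\nu}\bigl(2\sqrt{\xi\xi'}/\tau\bigr).
\]
The kernel behaves like $\xi'^{\,i\nu}$ at $\xi'=0$. The boundary term therefore selects the coefficient $\zeta/2$ of $\xi'^{-i\nu}$ in $h$, which gives the first formula. The convolution in that formula has the Laplace symbol $\lambda^{i\nu}K_{2i\nu}(2\sqrt{\lambda\xi})/\Gamma(2i\nu)$. Comparing the coefficients of $\xi^{i\nu}$ as $\xi\to0$, in distributions of $t$, gives $\Gamma(2i\nu)\bar\zeta=\Gamma(-2i\nu)\pa_t^{2i\nu}\zeta$. Now apply $\pa_t^{-i\nu}$.
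\end{proof}

\subsection{Proof of Proposition~\ref{orbit}}
A dilation of time multiplies $c$ by an arbitrary phase. So we may take $c=1/\Gamma(2i\nu)$, and it suffices to find $h$ as in Lemma~\ref{extension} with $\tr h=Z'$.

\smallskip\noindent\emph{Step 1. Contraction by a finite factor.}
Fix $a>0$. We claim that there are a nonincreasing $\theta\in H^1_{\rm loc}(\R)$, with $\theta(-\infty)=0$ and $\theta=-a$ on $t\ge0$, and a solution $h$ as in Lemma~\ref{extension}, defined for all $t$, such that
\begin{equation}\label{finite}
\begin{gathered}
\tr h=-\alpha e^{i\nu\theta}w,\quad w\ge0,\qquad\tr h=Z'\ \text{ on }t<0,\\
\|h(t)\|\le C_ae^{\Lambda t}\quad(t\le0),\qquad\|h(t)\|\le C_ae^{\Lambda e^at}\quad(t\ge0).
\end{gathered}
\end{equation}

Take $L$ large with $\Re(\alpha e^{i\nu L})=0$, and fix a nonzero function $0\le\chi_0\in C_c^\infty(0,1)$. For $-a\le\theta\le0$ consider the Dirichlet operator
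\[
\cA^L_\theta=e^{-y}\bigl(\pa_y^2+\nu^2+\kappa(\theta)\chi_0(y+L)\bigr)\quad\text{on }(-L,L).
\]
Let $f_\theta$ solve the differential equation $\cA^L_\theta f_\theta=0$, with $W[f_\theta]=-\alpha e^{i\nu\theta}$ on $y\ge1-L$. The Pr\"ufer angle increases strictly and without bound with the potential. Hence there is a smooth decreasing function $\kappa$, independent of $L$, with $\kappa(0)=0$ and $f_\theta(-L)=0$.

The shooting function for $\cA_\theta^L$ converges to that for $\cA_\theta$, locally uniformly in $\Re\lambda>0$ and uniformly in $\theta$. So $\cA^L_\theta$ has an eigenvalue $\Lambda^L(\theta)$ that is continuous in $\theta$ and tends to $\Lambda e^{-\theta}$. The number $j$ of interior zeros of its eigenfunction is independent of $\theta$.

Now let $\theta:[-L,0]\to[-a,0]$ be nonincreasing. Extend it by $0$ to the left and by $-a$ to the right. By counting dimensions, the equation $h_t=\cA^L_{\theta(t)}h$ has a nonzero solution on $\R$ such that
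\begin{itemize}
\item $h(-L)$ lies in the span of the top $j+1$ eigenfunctions of $\cA_0^L$;
\item $h(0)$ is orthogonal to the top $j$ eigenfunctions of $\cA^L_{-a}$.
\end{itemize}
We use Angenent's theorem \cite[Theorem C]{An}. It applies to nonzero solutions of a scalar parabolic Dirichlet problem with smooth leading coefficient and bounded potential. It states that the number of zeros is finite and nonincreasing, and drops whenever there is a multiple zero, including one at an endpoint.

Our solution has at most $j$ interior zeros near $t=-\infty$ and at least $j$ near $t=+\infty$. So the number is always $j$, and
\[
w(t):=h_y(t,-L)/f_{\theta(t)}'(-L)
\]
never vanishes. This also shows that $h$ is unique up to a factor. Normalize it by $w>0$ and $\|h(0)\|=1$. It then depends continuously on $\theta\in L^1(-L,0)$. Define $\hat\theta$ by
\[
1-e^{\sigma\hat\theta(t)}=(1-e^{-\sigma a})\int_{-L}^tw\Big/\int_{-L}^0w.
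\]
The admissible functions $\theta$ form a compact convex subset of $L^1$. Schauder's theorem gives a fixed point $\hat\theta=\theta$, and it is Lipschitz.

For this fixed point let $n=\|h\|^2$. The potential increases with time, so $n''\ge4\|h_t\|^2$. Hence $n'/(2n)$ increases from $\Lambda^L(0)$ to $\Lambda^L(-a)$, and $\int_{-\infty}^t\|h_t\|^2\le n'(t)/4$. Integration in $y$ gives, for $1-L\le y\le1$,
\[
|W[h]+\alpha e^{i\nu\theta}w|\le C_ae^{y/2}\|h_t\|,\qquad\text{and hence}\qquad w\le C_a(\|h\|+\|h_t\|).
\]
Along a sequence $L\to\infty$, the functions $\theta$ converge pointwise and $h,h_t,w$ converge weakly. Also $h$ converges strongly in $L^2$ on sets where $|t|$ and $\xi$ are bounded. The limit satisfies $\tr h=-\alpha e^{i\nu\theta}w$ and the growth bounds in \eqref{finite}.

The limit is not zero. Indeed, for $\chi_+=1-\chi(y-y_0)$, integration by parts gives $\langle\chi_+^2h,h_t\rangle\le Ce^{-y_0}n$, while $\langle h,h_t\rangle\ge\Lambda^L(0)n$. For large $y_0$, the quantity $\int_{-1}^0\langle(1-\chi_+^2)h,h_t\rangle\,dt$ is therefore bounded below, and it passes to the limit. By \eqref{rep}, $\int_{-\infty}^0w>0$. So the fixed-point relation passes to the limit as well. Multiplying $h$ by a positive constant gives \eqref{finite}.

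\smallskip\noindent\emph{Step 2. Two monotonicity formulas.}
From now on constants are independent of $a$. Denote by a superscript $\varkappa$ the translation of time by $\varkappa>0$. By \eqref{Green},
\[
\frac d{dt}\langle h,h^\varkappa-h\rangle=2\langle h_t,h^\varkappa-h\rangle+\nu|\alpha|^2ww^\varkappa\sin\bigl(\nu(\theta-\theta^\varkappa)\bigr).
\]
Divide by $\varkappa$ and use Fatou's lemma. For $n=\|h\|^2$ we obtain, in distributions,
\begin{equation}\label{convex}
n''\ge4\|h_t\|^2+2\nu^2|\theta'||Z'|^2.
\end{equation}
Thus $n$ is log-convex, and by \eqref{finite} the function $e^{-2\Lambda t}n$ is nondecreasing.

Let $\psi=\cos\nu y+\int_{-\infty}^th$, so that $\psi_t=\cA\psi=h$ and $\tr\psi=Z$ for $t\le0$. Put
\[
g(\tau)=|Z(-\tau)|,\qquad G(\tau)=\int_1^\infty g(\tau z)\,z^{-2}dz.
\]
The function $g$ is nondecreasing and $|Z'(-\tau)|=|\alpha|g'(\tau)/\sigma$. Integrate \eqref{rep} in $\xi$, integrate by parts in $\tau$, and use \eqref{W}. This gives
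\begin{equation}\label{pointwise}
\int_0^\xi|h(t,\xi')|\,d\xi'+|W[\psi](t,\xi)|\le CG(|t|+\xi).
\end{equation}

For $T>0$ introduce $s=-\log(T-t)$, $z=y+s$ and $\psi=(T-t)^\sigma\Psi(s,z)$. Then
\[
\Psi_s=e^{-z}(\Psi_{zz}+\nu^2\Psi)-\Psi_z+\sigma\Psi,\qquad\tr\Psi=\tilde Z:=\bigl(\ell/(T-t)\bigr)^\alpha.
\]
The operator on the right is symmetric for the measure $\exp(z-e^z)\,dz$, with the same boundary form as in \eqref{Green}. Let $\|\cdot\|_*$ be the corresponding norm, and put $I=\|\Psi\|_*^2$. The computation above now gives
\[
\tfrac12I''=2\|\Psi_s\|_*^2-\frac{\nu^2}{2\sigma}\bigl(|\tilde Z|^2\bigr)'.
\]
By \eqref{pointwise}, $I\le Ce^{2\sigma s}G(e^{-s})^2$. In particular $I$ and $\tilde Z$ vanish at $s=-\infty$, and
\begin{equation}\label{GK}
\frac{\nu^2}{2\sigma}|\tilde Z|^2=2J-\frac12I',\qquad J(s)=\int_{-\infty}^s\|\Psi_s\|_*^2.
\end{equation}

Let $s_0=-\log T$ and $S_T=\sup_{\tau\ge T}\tau^{-\sigma}g(\tau)$. Then $I\le CS_T^2$ for $s\le s_0$. Integrating \eqref{GK} over $[s_0-1,s_0]$ gives $J(s_0-1)\le CT^{-2\sigma}G(T)^2$. Next, for $\tau\ge T$, integrate \eqref{GK} over the interval $e\tau\le e^{-s}\le e^2\tau$, on which $|\tilde Z|\ge C^{-1}\tau^{-\sigma}g(\tau)$. This gives
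\[
S_T^2\le CJ(s_0-1)+CS_TJ(s_0-1)^{1/2}.
\]
Therefore
\begin{equation}\label{ST}
S_T\le CT^{-\sigma}G(T)\qquad\text{for every }T>0.
\end{equation}

\smallskip\noindent\emph{Step 3. A bound independent of $a$.}
Let $\ell_0=e^{-a}$ and $S=S_{\ell_0}$. For $t>0$ the function $h$ evolves under $\cA_{-a}$. By \eqref{finite}, it has no component along $e_\lambda$ for $\lambda>\Lambda/\ell_0$. For the other positive eigenvalues, \eqref{pointwise} gives
\[
|\langle h(0),e_\lambda\rangle|\le C\lambda^{1/2}G(1/\lambda)\le CS\lambda^{1/2-\sigma}.
\]
The eigenvalues form a geometric sequence and $\sigma<1$. Hence
\[
n'(0+)\le2\sum_{0<\lambda\le\Lambda/\ell_0}\lambda\langle h(0),e_\lambda\rangle^2\le CS^2\ell_0^{2\sigma-2}.
\]
The last term in \eqref{convex} is a positive multiple of $|(g^{2/3})'|^3$. Integrating \eqref{convex} and using H\"older's inequality, we find
\[
g(\tau)\le C\ell_0^\sigma+CS\ell_0^{\sigma-1}\tau.
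\]
Use this for $\tau\le\ell_0$, and use $g(\tau)\le S\tau^\sigma$ for $\tau\ge\ell_0$. Then \eqref{ST} with $T=\varkappa\ell_0$, $0<\varkappa<1$, yields
\[
S\le S_T\le C\varkappa^{-\sigma}+C\varkappa^{1-\sigma}\log(e/\varkappa)\,S.
\]
A small fixed $\varkappa$ gives $S\le C$. That is,
\begin{equation}\label{typeI}
\ell(t)\le C(|t|+e^{-a})\qquad(t\le0).
\end{equation}

\smallskip\noindent\emph{Step 4. The limit $a\to\infty$.}
By \eqref{rep}, $\|h(t)\|\le C\int_0^\infty|Z'(t-\tau)|\tau^{-1/2}d\tau$. Since $\|h\|$ is nondecreasing and $\int|Z'|\le C$, integration over $(t,0)$ gives $\|h(t)\|\le C|t|^{-1/2}$. Hence $\|h(t)\|\le Ce^{\Lambda t}$ for $t\le-1$.

By \eqref{convex} and \eqref{Green}, $h_t$ and $Z'$ are locally bounded in $L^2$ on $t<0$, with the same exponential decay. We may therefore let $a\to\infty$ along a sequence. The limit solves \eqref{core}, with $1-\ell=O(e^{\Lambda t})$ and, by \eqref{typeI}, $\ell\le C|t|$.

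Inequality \eqref{ST} persists. If $g$ vanished near $0$, the right side of \eqref{ST} would tend to zero with $T$, which is impossible. Thus $\ell>0$ on $t<0$.

Formula \eqref{GK} now holds with $T=0$, and $I$ and $\tilde Z$ are bounded. Averaging it shows that $J(\infty)<\infty$. Also $J(\infty)>0$, since $\Psi$ vanishes at $s=-\infty$ and is not zero. It follows that $\int_s^{s+1}|I'|\to0$. So $|\tilde Z|^2$ tends to $4\sigma\nu^{-2}J(\infty)$ in $L^1$ on unit intervals. As $\ell$ is monotone, $\ell/|t|$ has a positive limit $b_*$.

Suppose that $\ell$ is constant on an interval $(t_1,t_2)$. The function
\[
t\longmapsto\Im\Bigl(\frac c{\Gamma(-i\nu)}\int_{-\infty}^{t_1}(t-t')^{-1-i\nu}Z'(t')\,dt'\Bigr)
\]
vanishes there, and by analyticity it vanishes for all $t>t_1$. Its leading term as $t\to\infty$ shows that $Z(t_1)=1$. Then $h=0$ for $t<t_1$, which contradicts the log-convexity of $n$. So $\ell$ is strictly decreasing.

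\smallskip\noindent\emph{Step 5. Regularity.}
For a constant $c'\neq0$, the operator $f\mapsto\Im(c'\pa_t^{i\nu}f)$ on real functions has the symbol
\begin{equation}\label{symbol}
\frac1{2i}\bigl(c'(i\omega)^{i\nu}-\bar c'(i\omega)^{-i\nu}\bigr),
\end{equation}
whose modulus is at least $|c'|\sinh(\pi\nu/2)$. By Mikhlin's theorem the operator is invertible on $L^p(\R)$ for $1<p<\infty$, uniformly in the phase of $c'$.

Near $t_0<0$, rescale time by $\min(|t_0|,1)$ and divide $Z$ by $|Z(t_0)|$. The rescaled functions $\theta$ are equicontinuous, and $Z$ grows at most like $|t|^\sigma$ in the past. Let $k\ge1$, and suppose that $Z$ is locally bounded in $W^{k-1,p}$ for all $p<\infty$. Let $\zeta$ and $\vartheta$ be difference quotients of $Z^{(k-1)}$ and $\theta^{(k-1)}$.

On the support of a narrow cutoff $\chi_0$ we have $\zeta=(\alpha Z(t_0)+o(1))\vartheta$, up to terms bounded in $L^p$. Moreover
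\[
\Im\bigl(c\,\pa_t^{i\nu}(\chi_0\zeta)\bigr)=\Im\bigl(c\,[\pa_t^{i\nu},\chi_0]\zeta\bigr)
\]
is bounded in $L^p$. Indeed, the commutator has order $-1$, and the distant past contributes at most $C\int_1^\infty\tau^{\sigma-1-k}d\tau$. Hence $\chi_0\vartheta$ is bounded in $L^p$. By induction, $|(\ell\pa_t)^k\theta|\le C_k$ for all $k\ge1$. Interpolation gives the stated asymptotics, for any $\lambda_*<\Lambda$.\qed

\subsection{Proof of Proposition~\ref{surj}}
Let $ds=dt/\ell$, so that $s$ ranges over $\R$. Define
\[
\mathcal Pv=\ell^{1-\sigma}e^{-\lambda_0t}\Im\bigl(c\,\pa_t^{1+i\nu}(\alpha Ze^{\lambda_0t}v)\bigr).
\]
In the variable $s$ this is a pseudodifferential operator of order one, uniformly elliptic by \eqref{symbol}. Its kernel decays exponentially off the diagonal, because $\lambda_0>0$ and $\sigma<1$. At each end it converges to a convolution operator.

At $s=-\infty$ the symbol is a multiple of $\lambda(c\alpha\lambda^{i\nu}-\overline{c\alpha}\lambda^{-i\nu})$, where $\Re\lambda=\lambda_0$. This vanishes only on the geometric sequence
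\[
\Sigma=\{\lambda>0:\ c\alpha\lambda^{i\nu}\in\R\}.
\]
We take $\lambda_0\notin\Sigma$. At $s=+\infty$, the limit of the differentiated equation \eqref{core} gives $cb_*^{i\nu}/\Gamma(-\alpha)\in\R$. By \eqref{frac}, the limit operator multiplies $|t|^{-i\omega}$ by a nonzero constant times
\[
\Gamma(1-\sigma+i\omega)\left(\frac{\Gamma(1-\alpha)}{\Gamma(i\omega-\alpha)}-\frac{\Gamma(1-\bar\alpha)}{\Gamma(i\omega-\bar\alpha)}\right).
\]
For real $\omega\ne0$ the two fractions have different moduli, since $|\Gamma(-\sigma+iy)|$ decreases strictly with $|y|$. For $\omega=0$ their difference is $-2i\nu$. Both limit operators are thus invertible. Patching their inverses with a local parametrix shows that $\mathcal P:H^1\to L^2$ is Fredholm.

Its cokernel consists of the real functions $p(t)$ with $\ell^\sigma e^{\lambda_0t}p\in L^2(ds)$ that annihilate $\Im(c\,\pa_t^{1+i\nu}(\alpha Zv))$ for all test functions $v$. These finite-dimensional spaces decrease as $\lambda_0\downarrow0$. If none of them is zero, they contain a common element $p\ne0$.

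Let $p^*$ be the transpose of $\pa_t^{1+i\nu}$ applied to $p$. By ellipticity, $\ell^{1+\sigma}e^{\lambda_0t}p^*\in L^2(ds)$ for all small $\lambda_0$. The function $c\alpha Zp^*$ is real, so
\begin{equation}\label{sine}
|\Im(c\alpha p^*)|=|c\alpha p^*|\,|\sin\nu\theta|.
\end{equation}
For $\lambda,\lambda'>0$, the function $e^{\lambda t}-e^{\lambda't}$ is $O(|t|)$ at $0$ and may be paired with $p^*$. With $\hat p(\lambda)=\int pe^{\lambda t}dt\in\R$, we get
\begin{equation}\label{pair}
\int_{-\infty}^0p^*\,(e^{\lambda t}-e^{\lambda't})\,dt=\lambda^{1+i\nu}\hat p(\lambda)-\lambda'^{\,1+i\nu}\hat p(\lambda').
\end{equation}

Fix $\lambda'\in\Sigma$. Then $\int\Im(c\alpha p^*)(e^{\lambda t}-e^{\lambda't})\,dt$ vanishes for every $\lambda\in\Sigma$. By \eqref{sine} and $\theta=O(e^{\lambda_*t})$, this integral is analytic in $\Re\lambda>-\lambda_*$. Since $\Sigma$ accumulates at $0$, it vanishes identically. Differentiating in $\lambda$ and using uniqueness of the Laplace transform gives $\Im(c\alpha p^*)=0$. As $\theta$ is strictly monotone, \eqref{sine} gives $p^*=0$. By \eqref{pair}, $\lambda^{1+i\nu}\hat p(\lambda)$ is constant. Since $\hat p$ is real, $p=0$, a contradiction.

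So $\mathcal P$ is onto for some small $\lambda_0$, and $\mathcal{PP}^*:H^1\to H^{-1}$ is invertible. For small $|\kappa|$, conjugation by $\exp(\kappa\langle s-s_0\rangle)$ is a small perturbation, uniformly in $s_0$. The right inverse $\mathcal P^*(\mathcal{PP}^*)^{-1}$ therefore acts on uniformly local $L^2$. By ellipticity it maps uniformly local $H^k$ to uniformly local $H^{k+1}$. Apply it to $\ell^{1-\sigma}e^{-\lambda_0t}\Im(c\,\pa_t^{1+i\nu}\zeta)$ and multiply the result by $e^{\lambda_0t}$. One integration from $t=-\infty$ gives the required equation.\qed

\section{Main results}

The statements in this section use the original units. For a radial flow with the mass of $\rho_\mu$, let $X(t,\cdot):S_\mu\to\R^3$ send each sphere of the star to the sphere that encloses the same mass at time $t$. Set
\[
\mathfrak d_k(t)=\sum_{i+j\le k}\bigl\|(R_\mu-|\mathbf x|)^i\,\nabla^{i+1}\pa_t^j(X-\mathrm{id})(t)\bigr\|_{L^\infty(S_\mu)}.
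\]
The quantity $\mathfrak d_0$ is equivalent to the deformation norm of \cite{LW}. The weight reflects the fact that the equilibrium itself need not be smooth at its surface.

\begin{definition}[Classical radial solution]
A solution of \eqref{F} on a time interval is \emph{classical} if the following hold.
\begin{enumerate}[(C1)]
\item The map $X$ is $C^\infty$ in $(t,\mathbf x)$ for $\mathbf x\in S_\mu$, and every $\mathfrak d_k$ is locally bounded.
\item Each $X(t,\cdot)$ is a $C^1$ diffeomorphism of the closed ball onto its image.
\item The enthalpy vanishes at the moving surface, with a finite nonzero normal derivative.
\end{enumerate}
\end{definition}

\begin{theorem}[An orbit from the star to collapse]\label{main}
Assume \eqref{exponents}--\eqref{pressure}. There is $\mu_*$ such that, for every $\mu\ge\mu_*$, the Euler--Poisson system has a classical radial solution on $(-\infty,0)$ with the following properties.
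\begin{enumerate}[(i)]
\item There is $\lambda>0$ such that $\mathfrak d_k(t)\le C_ke^{\lambda t}$ for all $k\ge0$ and $t\le-1$.
\item In a neighborhood of $(t,\mathbf x)=(0,0)$,
\[
\rho(t,\mathbf x)\asymp\bigl(|t|+|\mathbf x|^{1/(2-\gamma)}\bigr)^{-2}.
\]
In particular, $\rho(t,0)\asymp|t|^{-2}\to\infty$ as $t\uparrow0$.
\item Outside any neighborhood of the center, $\nabla X$, $(\nabla X)^{-1}$ and $\nabla X_t$ stay bounded up to $t=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Collapse from arbitrarily small perturbations]\label{cor}
Fix $\mu\ge\mu_*$. For every $k$ and every $\varepsilon_0\in(0,1/2)$ there is a classical radial solution on an interval $[0,T)$, with the mass and energy of $(\rho_\mu,0)$, such that
\[
\mathfrak d_k(0)\le\varepsilon_0,\qquad T\le C_k\log(1/\varepsilon_0),\qquad\rho(t,0)\to\infty\quad(t\uparrow T).
\]
\end{corollary}

The corollary follows by translating the solution of Theorem~\ref{main} in time. Its energy is conserved and converges to that of the star as $t\to-\infty$.

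\begin{remark}
No nondegeneracy of the star is assumed, so extrema of the mass are included. The condition $\gamma_0>4/3$ serves only to bound the radii in Lemma~\ref{envelope}. Near $t=0$, the proof gives $t^2\rho(t,0)=(1+o(1))\rho_1(b_*\e)^{-2}$, where $o(1)\to0$ with $\e$. Different values of $\e$ thus give different orbits, and the number of collapsing orbits tends to infinity with $\mu$.
\end{remark}

\begin{remark}
As in the self-similar solutions of \cite{GHJ1,GHJS,S1,S2}, no point mass is present at the first singular time. We do not claim that this type of collapse is stable, nor do we describe the fate of a generic perturbation. The construction uses the many growing modes of a dense star. A Lane--Emden star with exponent in $(6/5,4/3)$ has only one.
\end{remark}

\section{Technical Preliminaries}

We return to the units \eqref{units}. Fix $\ell$, $\lambda_*$ and $\lambda_0$ from Section~3, with $c=2^{-i\nu}/\Gamma(i\nu)$. Constants are independent of $\e$ and of $\mu\ge\mu(\e)$, except in Subsection~\ref{sec:reg}.

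\subsection{Weighted spaces}
On $(-\infty,0)\times(0,x_*)$ define
\begin{gather*}
\tau=1-e^{t-x/2},\qquad\varrho=\e\tau+\frac x{1+x},\qquad\frac1d=1+\frac1x+\frac1{x_*-x},\qquad D=d\,\pa_x,\\
\sw=\Bigl(\frac{\e\tau}\varrho\Bigr)^\sigma e^{\lambda_0(t-x/2)},\qquad
\frac1\sfb=1+\Bigl(\frac{\e\tau}x\Bigr)^\beta+\frac1{(x_*-x)^2}.
\end{gather*}
Here $\tau\asymp\min(\ell+x,1)$ is the local time scale and $\varrho$ is the local length scale. The weight $\sw$ is the expected size of a perturbation. The weight $\sfb$ vanishes at the center and at the surface like the square of the acoustic distance.

Cover the domain, with bounded overlap, by rectangles with sides comparable to $\tau$ and $d$. We call them \emph{cells}. Let $[f]_k$ be the supremum over cells of the $H^k$ norm of $f$, after the cell is rescaled to unit size. From now on, a bound $f=O(F)$ includes the same bound for the derivatives of $f$ by $\tau\pa_t$ and $D$, up to the finite order in use. Put
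\begin{gather*}
\|f\|_{\cY^k}=[\varrho^2f/\sw]_k,\qquad\|\phi\|_{\cX^k}=[\phi/\sw]_k+[\tilde\phi/(\sfb\sw)]_k,\\
\tilde\phi=\phi-\chi\bigl(x/(\e\ell)\bigr)\phi(t,0)-\chi(x_*-x)\phi(t,x_*).
\end{gather*}
Up to a fixed loss of derivatives, $\phi\in\cX$ means $\phi=O(\sw)$ and $D\phi=O(\sfb\sw)$.

Mollify cell by cell, one-sidedly at $t=0$, and treat $\tilde\phi$ and the two boundary values separately. This gives smoothing operators on both scales of spaces, with
\begin{equation}\label{smoothing}
\|S_\Theta f\|_k\le C\Theta^{k-j}\|f\|_j,\qquad\|f-S_\Theta f\|_j\le C\Theta^{j-k}\|f\|_k\qquad(j\le k).
\end{equation}
The interpolation, product and composition inequalities also hold cell by cell.

\subsection{Waves on the singular star}
For constants $0<\eta<1<R$ let
\[
\cO=\{\eta\ell/8\le x\le3R\}.
\]
Traces of functions of $x$ are taken with $y=\log x$.

\begin{lemma}\label{waves}
Let $\lambda>0$.
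\begin{enumerate}[(i)]
\item If $\zeta\in\cT_\lambda$ and $\Im(c\,\pa_t^{i\nu}\zeta)=0$, then $\cB\varphi=0$ has a real solution with trace $\zeta$.
\item If $f=O(\tau^{\sigma-2}e^{\lambda t})$ is real and supported in $\cO$, then $\cB\varphi=f$ has a real solution whose trace $\zeta$ lies in $\cT_\lambda$.
\end{enumerate}
In both cases $\varphi$ is linear in the data and vanishes at $t=-\infty$. With a fixed loss of derivatives,
\begin{equation}\label{wavebounds}
\begin{aligned}
\varphi_t&=O\bigl(\tau^{\sigma-1}e^{\lambda(t-3x/4)}\bigr),\\
\varphi&=\Re(\zeta x^{-i\nu})+O\bigl(x^2\tau^{\sigma-2}e^{\lambda t}\bigr)\quad\text{for }x\le\ell.
\end{aligned}
\end{equation}
Consequently $\varphi-\Re(\zeta(0)x^{-i\nu})=O(\tau^\sigma)$ for $x\le1$.
\end{lemma}

\begin{proof}
For (i), let $F=c\,\pa_t^{i\nu}\zeta\in\cT_\lambda$ and
\[
\varphi=\int_0^\infty F(t-x\cosh z)\cos(\nu z)\,dz.
\]
This convolution has the Laplace symbol $K_{i\nu}(\lambda x)$. So $\cB\varphi=0$, and the trace is $\zeta$ by \eqref{K}.

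For (ii), define for radial functions $U$ on $\R^3$
\[
\mathcal IU(x)=x^{i\nu}\int_0^\infty U\bigl(\sqrt{x^2+z^2}\bigr)z^{-2i\nu}dz.
\]
On functions of $\sqrt{x^2+z^2}$, the radial Laplacian of $\R^3$ equals
\[
\pa_x^2+\frac{1+2i\nu}x\pa_x+\pa_z^2-\frac{2i\nu}z\pa_z.
\]
Hence $\cB\mathcal I=\mathcal I(\pa_t^2-\Delta)$. Abel's inversion formula gives $f=\mathcal If_3$ with
\[
f_3(t,r)=C_\nu\int_r^\infty\pa_x(x^{-i\nu}f)\,(x^2-r^2)^{-1/2+i\nu}dx.
\]
This function is smooth in $r^2$ and vanishes for $r\ge3R$. Its space-time derivatives of order $j$ are bounded by $C\tau^{\sigma-3-j}e^{\lambda t}$. Since $\sigma<1$, Kirchhoff's formula bounds those of its retarded potential $U$ by $C\tau^{\sigma-1-j}e^{\lambda(t-r)}$. Take $\varphi=\Re\,\mathcal IU$.

In both cases the formulas give
\[
|\pa_t^j\varphi|\le C\tau^{\sigma-j}\log(2+\tau/x)\,e^{\lambda(t-3x/4)}\qquad(j\ge1).
\]
The equation then bounds the $x$-derivatives where $x\gtrsim\tau$. For $x\lesssim\tau$, integrate
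\[
x\pa_xW[\varphi]=\frac i\nu x^{2+i\nu}(\varphi_{tt}-f)
\]
and its time derivatives. This removes the logarithm and proves \eqref{wavebounds}. The last assertion follows by integrating $\varphi_t$ from a time at which $\ell\asymp x$.
\end{proof}

\subsection{The approximate solution}
Let $\varphi_0$ be given by Lemma~\ref{waves}(i) with $\zeta=Z-1$ and $\lambda=\lambda_*$. Put $\chi_\e=\chi(x/(\sqrt\e\,\ell))$ and
\[
\Upsilon=\chi_\e\,Q\Bigl(\frac x{\e\ell}\Bigr)+(1-\chi_\e)A\Bigl(\frac\e x\Bigr)^\sigma\bigl(\cos(\nu\log x)+\chi(2\e x)\varphi_0\bigr).
\]
Let $\Upsilon_-$ be its limit as $t\to-\infty$, and let $\chi_O=\chi(4|t|)\chi(4x)$. Define
\[
u_0=\Upsilon+\chi_Ou_\infty+(1-\chi_O)(u_\mu-\Upsilon_-).
\]
Thus $u_0=u_\infty+\Upsilon$ near the singular point, and $u_0\to u_\mu$ as $t\to-\infty$.

\begin{lemma}\label{residual}
For each fixed $k$ and all $\mu\ge\mu(\e)$, one has $\|\cF(u_0)\|_{\cY^k}\le C\e^{\sigma/4}$. On a fixed ball of $\cX^5$, the map $\phi\mapsto\cF(u_0+\phi)$ and its first two derivatives satisfy tame estimates from $\cX^{k+4}$ to $\cY^k$, uniformly in $\e$ and $\mu$.
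\end{lemma}

\begin{proof}
Write
\[
\cF(u)=u_{tt}+u_t^2+4\pi r\rho P'(\rho)\,\pa_m\log\rho+me^{-3u},\qquad\log\rho=-3u-\log(4\pi u_m).
\]
On $x\le1$ the function $u_0$ satisfies $m\pa_mu_0\asymp1$, $\rho\asymp\varrho^{-2}$, $D\log\rho=O(\sfb)$ and $r\rho P'/m\asymp\varrho^{-2}\sfb^{-1}$. Hence $\varrho^2\cF(u_0+\phi)$ is a uniformly smooth function of
\[
\phi,\qquad D\phi/\sfb,\qquad D^2\phi/\sfb,\qquad\varrho\phi_t,\qquad\varrho^2\phi_{tt}.
\]
On $x\ge1$ put $v=u-u_\mu$, so that $\rho=\rho_\mu e^{-3v}/(1+v_x/\pa_xu_\mu)$. By Lemma~\ref{envelope}, $\cF$ is a smooth function of the same arguments. Its linear part \eqref{lin2} has bounded coefficients. Its higher derivatives grow at most like powers of $x$, and these are absorbed by the additional factors $\sw$. The tame estimates follow.

We turn to the residual. By \eqref{Q} and \eqref{wavebounds}, the two expressions joined in $\Upsilon$ differ on $x\asymp\sqrt\e\,\ell$ by
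\[
(\e\ell/x)^\sigma\,O\bigl((\e\ell/x)^\sigma+x^2/\ell^2\bigr)=O\bigl(\e^{\sigma/2}(\e\tau/\varrho)^\sigma\bigr).
\]
The same bound holds for $(1-\chi_O)(u_\mu-u_\infty-\Upsilon_-)$ on $x\le1$.

For $x\le2\sqrt\e\,\ell$, the function $u_\infty+Q$ solves the static equation at each time, and the time derivatives carry a factor $\varrho^2/\tau^2\le C\e$. For $\sqrt\e\,\ell\le x\le1$, the outer expression is $O((\e\tau/x)^\sigma)$ by Lemma~\ref{waves}. It solves the linearized equation \eqref{B}, so the error is quadratic. For $1\le x\le1/\e$, the coefficients of $\cF'(u_\mu)$ differ from those in \eqref{B} by $O(\e^\sigma)$. The cutoff $\chi(2\e x)$ causes an exponentially small error. Altogether
\[
\varrho^2\cF(u_0)=O\bigl(\e^{\sigma/2}(\e\tau/\varrho)^\sigma\bigr).
\]
Since $\cF(u_\mu)=0$, we also have $\varrho^2\cF(u_0)=O((\e\tau/\varrho)^\sigma e^{\lambda_*(t-x/2)})$. Take the geometric mean of the two bounds and use $\lambda_0<\lambda_*/2$.
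\end{proof}

\begin{remark}[Integration from an endpoint]\label{endpoint}
Suppose that $\cF'(u)\phi=O(\sw\varrho^{-2})$ near the center or the surface, and that the flux $r^2N^2\phi_m$ vanishes there. Suppose also that $\phi=O(\sw\sfb^{-p})$, where $p\ge0$ and $r^2\sfb^{-p}$ is integrable in $m$. Integrating \eqref{lin2} from the endpoint gives $D\phi=O(\sw\sfb^{1-p})$. After finitely many repetitions, $\phi=O(\sw)$ and $D\phi=O(\sfb\sw)$. The number of derivatives lost depends only on $p$.
\end{remark}

\section{Collapse of Nonrotating Stars}

Put $\delta=|\log\e|^{-2}$. The following estimate is proved in Section~7.

\begin{proposition}\label{linear}
There is an integer $k_0\ge5$ with the following property. Let $k_1$ be given, let $\e$ be sufficiently small with $\e^{i\nu}=1$, and let $\mu\ge\mu(\e)$. If $\phi\in\bigcap_k\cX^k$ and $\|\phi\|_{\cX^{k_0}}\le\delta$, then $\cF'(u_0+\phi)$ has a right inverse $\cG$ such that, for $k\le k_1$,
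\[
\|\cG f\|_{\cX^k}\le|\log\e|^C\bigl(\|f\|_{\cY^{k+k_0}}+\|\phi\|_{\cX^{k+k_0}}\|f\|_{\cY^{k_0}}\bigr).
\]
\end{proposition}

\subsection{Construction of the solution}
We use Newton's method with smoothing; compare \cite{Ha}. Set
\[
p=8k_0+4,\qquad k_1=20k_0+12,\qquad\Theta_0=\e^{-\sigma/(5p)},\qquad\Theta_{n+1}=\Theta_n^{3/2}.
\]
Starting from $\phi_0=0$, let
\[
f_n=\cF(u_0+\phi_n),\qquad\dot\phi_n=\cG f_n,\qquad\phi_{n+1}=\phi_n-S_{\Theta_n}\dot\phi_n,
\]
where $\cG$ is the right inverse at $\phi_n$. We claim that, for small $\e$,
\begin{equation}\label{NM}
\|f_n\|_{\cY^{2k_0}}\le\Theta_n^{-p},\qquad
\|\phi_n\|_{\cX^{k_1+2k_0}}\le\Theta_n^{4k_0+2},\qquad
\|\phi_n\|_{\cX^{8k_0}}\le\sum_{j<n}\Theta_j^{-1}.
\end{equation}
The last sum is at most $2/\Theta_0\le\delta$. For $n=0$ the claim is Lemma~\ref{residual}.

Assume \eqref{NM} for $n$. Every fixed power of $|\log\e|$ is much smaller than $\Theta_0^{1/4}$. So Proposition~\ref{linear} and Lemma~\ref{residual} give
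\[
\|\dot\phi_n\|_{\cX^{k_0}}\le\Theta_n^{1/4-p},\qquad\|\dot\phi_n\|_{\cX^{k_1}}\le\Theta_n^{4k_0+9/4}.
\]
By \eqref{smoothing}, $\|\phi_{n+1}-\phi_n\|_{\cX^{8k_0}}\le\Theta_n^{-1}$ and $\|\phi_{n+1}\|_{\cX^{k_1+2k_0}}\le\Theta_n^{6k_0+3}=\Theta_{n+1}^{4k_0+2}$. Taylor's formula gives
\begin{align*}
\|f_{n+1}\|_{\cY^{2k_0}}&\le C\|(1-S_{\Theta_n})\dot\phi_n\|_{\cX^{3k_0}}+C\|S_{\Theta_n}\dot\phi_n\|_{\cX^{3k_0}}^2\\
&\le C\Theta_n^{7k_0+9/4-k_1}+C\Theta_n^{4k_0+1/2-2p}\le\Theta_{n+1}^{-p}.
\end{align*}
This proves \eqref{NM}. In the limit we obtain
\begin{equation}\label{solution}
u=u_0+\phi,\qquad\cF(u)=0,\qquad\|\phi\|_{\cX^{8k_0}}\le2\e^{\sigma/(5p)}.
\end{equation}

\subsection{Proof of Theorem~\ref{main}}\label{sec:reg}
Fix such an $\e$ and put $\mu_*=\mu(\e)$. Constants may now depend on $\e$ and $\mu$.

By \eqref{solution} and the proof of Lemma~\ref{residual}, $\rho\asymp\varrho^{-2}$ on $x\le1$. There $r\asymp x^{2-\gamma}$ for $x\ge\e\ell$, and $r\le C(\e\ell)^{2-\gamma}$ otherwise. This proves (ii). Away from $x=0$, the functions $u-u_\mu$ and $\log(\rho/\rho_\mu)$ and their time derivatives are bounded. This proves (iii).

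It remains to prove (i) for all $k$ and to check (C1)--(C3). Work on $t\le t_1<0$ and let $v=u-u_\mu$. Let $\xi=\int_0^mdm/N_\mu\in(0,\xi_*)$ and $\hat d=\xi(\xi_*-\xi)$. The equation has the form
\[
v_{tt}+v_t^2=c_1v_{\xi\xi}+c_2.
\]
Here $c_1\asymp1$ and $c_2$ are smooth functions of $(v,v_\xi/\hat d)$, with bounded derivatives by $\hat d\,\pa_\xi$. Put
\[
E_k(t)^2=\int_0^Mr^2\bigl(|\pa_t^{k+1}v|^2+N^2|\pa_t^kv_m|^2\bigr)\,dm.
\]
Suppose that $E_j\le Ce^{\lambda_0t}$ for all $j\le k$. By \eqref{solution} this holds for $k=7k_0$.

Integrate the time-differentiated equation from the two endpoints, as in Remark~\ref{endpoint}. By Hardy's inequality and induction on $j$, the norm of $\pa_t^j(v_\xi/\hat d,v_{\xi\xi})$ in $L^2(r^2dm)$ is at most $C(E_{j+1}+e^{\lambda_0t})$. Repeated integration gives pointwise bounds $Ce^{\lambda_0t}$ for $j\le k-k_0$. Here we take $k_0$ larger than the fixed loss in that remark.

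Now $\cF'(u)\pa_t^{k+1}v$ is a sum of products of at least two factors $\pa_t^j(v,v_t,v_\xi/\hat d,v_{\xi\xi})$ with $1\le j\le k$. At most one factor has $j>(k+1)/2$, and the others are bounded pointwise. The energy identity for \eqref{lin2} therefore gives
\[
E_{k+1}'\le Ce^{\lambda_0t}(E_{k+1}+1).
\]
To justify this, replace the last time derivative by a difference quotient. The corresponding energy is finite and tends to zero at $-\infty$, and the constants are uniform. Gronwall's inequality gives $E_{k+1}\le Ce^{\lambda_0t}$. By induction, all time derivatives of $v$ and $v_\xi/\hat d$ are $O(e^{\lambda_0t})$. The equation gives the same for their derivatives by $\hat d\,\pa_\xi$.

Near the center let $z=m^{2/3}$ and $f=r/m^{1/3}$. Then
\[
\pa_zP(\rho)=-\frac3{8\pi}\bigl(f_{tt}f^{-2}+f^{-4}\bigr),\qquad
f(t,z)^3=\frac3{4\pi}\int_0^1\frac{d\kappa}{\rho(t,\kappa^{2/3}z)}.
\]
Each use of these identities gains one derivative in $z$. So $f$ is smooth in $(t,z)$ and converges exponentially, with all derivatives, to its static value. This proves (i) and (C1).

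At the surface,
\[
P(\rho)=\int_m^M\frac{r_{tt}+m'/r^2}{4\pi r^2}\,dm',
\]
with a continuous integrand. Hence $\rho/\rho_\mu$, which is bounded above and below, is continuous up to $m=M$. This gives (C2). It also shows that the enthalpy slope $-(r_{tt}+m/r^2)$ is finite and nonzero there, which is (C3).\qed

\section{Proof of Proposition~\ref{linear}}

Let $u=u_0+\phi$ and $\cL=\cF'(u)$, and write $\|f\|_k=\|f\|_{\cY^k}$. We choose constants in the order $\eta$, $R$, $\Theta$, $\e$, $\mu$. The order $k\ge1$ ranges over a finite set determined by $k_1$. The number $k_0$ denotes a loss of derivatives that is independent of $k$; it is enlarged finitely many times.

The coefficient bounds below hold for derivatives of order $j$ with an additional factor $1+\delta^{-1}\|\phi\|_{\cX^{j+k_0}}$. The coefficients enter only through products, compositions and ordinary differential equations. By the interpolation inequalities (see \cite{Ha}), each estimate of order $k$ thus acquires one more term. That term is $|\log\e|^C\|\phi\|_{\cX^{k+k_0}}$ times the norm of $f$ in the estimate of lowest order, and at the lowest order it is absent. We do not display it until the last step.

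\subsection{The exterior problem}
Let $\chi_1=1-\chi(4x/(\eta\ell))$. For large constants $M_0$ and $R_0$, put
\[
N_\sharp=N_*+\Bigl(1-\chi\Bigl(\frac{16x}{\eta\ell}\Bigr)\Bigr)(N-N_*),\qquad
q_\sharp=\frac{M_0\chi(x)}{x^2}+\Bigl(1-\chi\Bigl(\frac x{R_0}\Bigr)\Bigr)q.
\]
Then $N_\sharp/N_*=1+O(\e^\sigma)$, and $N_\sharp=N$ for $x\ge\eta\ell/8$. On $x\ge1$, Lemma~\ref{envelope} gives $q=O(x^{-2}+\e^\sigma)$ and $q_t=O(\e^\sigma)$.

\begin{lemma}\label{exterior}
There is a linear map $f\mapsto\phi^e$ such that $(\cL+q_\sharp-q)\phi^e=\chi_1f$ for $x\ge\eta\ell/8$. On cells with $\eta\ell/8\le x\le x_*-1$,
\[
[\phi^e/\sw]_{k+1}\le C\|f\|_k.
\]
Moreover $\|\chi_1\phi^e\|_{\cX^k}\le C\|f\|_{k+k_0}$.
\end{lemma}

\begin{proof}
We take $\phi^e=\psi/r$, where
\begin{equation}\label{ext}
\psi_{tt}-\mathcal E\psi+q_\sharp\psi=F:=r\chi_1f,\qquad\mathcal E=\pa_mN_\sharp^2\pa_m,\qquad0<m<M.
\end{equation}
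For smooth $f$ that vanishes near $t=-\infty$, let $\psi$ be the forward solution of finite energy. Its flux vanishes at the surface. The general case follows by approximation from the estimates below.

Fix a cell with center $(t_0,x_0)$, where $\tau=\tau_0$. For a small $\kappa>0$ put
\[
\omega=\tau^{-2\sigma}e^{-2\lambda_0(t-x/2)}\exp\bigl(-\kappa(|t-t_0|+|x-x_0|+|\log(\tau/\tau_0)|)\bigr).
\]
With $\psi_j=\pa_t^j\psi$, define
\begin{align*}
\mathsf E_j&=\iint\tau^{2j-1}\omega\bigl(\psi_{j+1}^2+(\pa_x\psi_j)^2+(1+x^{-2})\psi_j^2\bigr)\,dm\,dt,\\
\mathsf F_j&=\iint\tau^{2j+1}\omega\,|\pa_t^jF|^2\,dm\,dt.
\end{align*}
The integrals are first taken over $t\le t_1<0$, and then $t_1\uparrow0$. On $x\ge1$ we have $-\omega_t\ge C^{-1}\omega$, and hence
\begin{equation}\label{timeHardy}
\int\omega g^2\,dt\le C\int\omega g_t^2\,dt
\end{equation}
for functions $g$ that vanish near $t=-\infty$.

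Let $j\ge1$ and $\omega_j=\tau^{2j}\omega$. Apart from its last factor, $\omega_j$ is an increasing function of $x/2-t$, because $j>\sigma$. For small $\kappa$ and $\e$,
\[
-\pa_t\omega_j-(N_\sharp/N_*)|\pa_x\omega_j|\ge C^{-1}\omega_j/\tau.
\]
Apply $\pa_t^j$ to \eqref{ext}, multiply by $\omega_j\psi_{j+1}$ and integrate. The term with $M_0$ has a favorable sign. The potential on $x\ge R_0$ is absorbed by \eqref{timeHardy} when $R_0$ is large.

The commutator is supported in $x\ge\eta\ell/16$, where it is bounded by
\[
C\e^\sigma\sum_{i<j}\tau^{i-j}\bigl(|\mathcal E\psi_i|+|\pa_x\psi_i|/d+|\psi_i|\bigr).
\]
The equation expresses $\mathcal E\psi_i$ through $\psi_{i+2}$, $q_\sharp\psi_i$, $\pa_t^iF$ and lower commutators. Near the surface, $N_\sharp^2\pa_m\psi_i=-\int_m^M\mathcal E\psi_i\,dm$. So Hardy's inequality and Lemma~\ref{envelope} bound $\pa_x\psi_i/d$ by $\mathcal E\psi_i$ in $L^2(dm)$ there. We obtain
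\[
\mathsf E_j\le C\sum_{i\le j}\bigl(\mathsf F_i+\e^{2\sigma}\mathsf E_i\bigr)\qquad(j\ge1).
\]

For $j=0$, the region $x\ge1$ is covered by \eqref{timeHardy}. For $x\le1$, multiply \eqref{ext} by $\chi(x)\tau^{-1}\omega\psi$ and integrate by parts in $m$ only. Since $|\pa_x\log(\omega/\tau)|\le C/x$, the spatial part is coercive for large $M_0$. This gives $\mathsf E_0\le C(\mathsf F_0+\mathsf E_1)$. For small $\e$ we conclude that
\[
\sum_{j\le k}\mathsf E_j\le C\sum_{j\le k}\mathsf F_j.
\]

We have $N_*r^2\asymp\tau^{2\sigma+1}$ on $\eta\ell/8\le x\le1$. On $x\ge1$ this function varies polynomially, by Lemma~\ref{envelope}. The last factor of $\omega$ therefore makes the contributions of the cells summable, and
\[
\mathsf F_j\le C\e^{2\sigma}\bigl(\tau^{-2\sigma-1}N_*r^2\bigr)(t_0,x_0)\,\|f\|_j^2.
\]
The remaining $x$-derivatives on the fixed cell come from \eqref{ext}. This proves the first estimate. The second follows from the energy bound near the surface and Remark~\ref{endpoint}.
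\end{proof}

\subsection{The interior problem}
Let $ds=dt/\ell$ and $\mathsf a=\ell^{-1}\int_0^mdm/N$. On $x\le10\eta\ell$ we have $\ell\mathsf a_t=O(\mathsf a)$ and $D\mathsf a\asymp\mathsf a$. The characteristics there satisfy $d\mathsf a/ds=\pm1+\ell\mathsf a_t$. Let $s_-$ and $s_+$ be the values of $s$ at which the outgoing and incoming characteristics through a point meet the center. Integration gives $s_\pm=s\pm\mathsf a+O(\mathsf a^2)$. For small $\eta$, the functions
\[
\sfs=\tfrac12(s_++s_-),\qquad\sy=\tfrac12(s_+-s_-)
\]
are therefore coordinates whose range contains $\R\times(0,4\eta)$. Cells are comparable to unit squares in $(\sfs,\log\sy)$. Also $\sy\ell/x$ is close to one for $x\ge\eta\ell/8$, and $\sfb\asymp\min(1,\sy/\e)^2$.

Let $\Box=-N\pa_tN^{-1}\pa_t+(N\pa_m)^2$, the wave operator of the metric $-dt^2+N^{-2}dm^2$. For $\Psi=N^{1/2}r\dot\phi$, formula \eqref{lin1} becomes
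\begin{equation}\label{Liouville}
N^{1/2}r\,\cL\dot\phi=-\Box\Psi+\bigl(q+N^{-1/2}\Box N^{1/2}\bigr)\Psi.
\end{equation}
In the new coordinates the right side is
\[
\pa_ts_+\,\pa_ts_-\,(\Psi_{\sfs\sfs}-\Psi_{\sy\sy}+U\Psi),\qquad\text{with}\quad\ell^2\,\pa_ts_+\,\pa_ts_-=1+O(\sy).
\]

Let $U_0(y)$ be the potential in \eqref{Liouville} for the static solution $u_\infty+Q(x)$, as a function of its own acoustic distance $y$. By \eqref{B} and \eqref{Q},
\begin{equation}\label{U0}
U_0=\frac2{y^2}+O(1)\quad(y\to0),\qquad U_0=-\frac{1/4+\nu^2}{y^2}+O(y^{-2-\sigma})\quad(y\to\infty).
\end{equation}
At each time, $N$ differs from its value for $u_\infty+Q(x/(\e\ell))$ by a factor $1+O(\delta)$, and $\ell^2q$ differs by $O(\delta\sy^{-2})$. The time derivatives of $N$ contribute $O(1)$ to $U$. Hence, with constants independent of $\eta$,
\begin{equation}\label{U1}
U=\e^{-2}U_0(\sy/\e)+U_1,\qquad U_1=O(\delta\sy^{-2}+\sy^{-1}).
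\end{equation}

Let $\mathsf G_\omega(\sy,\sy')$ be the Green function of
\[
-\pa_\sy^2+\chi(\sy/\eta)\,\e^{-2}U_0(\sy/\e)-\omega^2
\]
formed from the solution $\psi_1$ that is regular at $0$ and the solution $\psi_2$ that is a multiple of $e^{-i\omega\sy}$ for $\sy\ge2\eta$.

\begin{lemma}\label{resolvent}
Let $\eta$ belong to a suitable geometric sequence tending to zero, and let $\e/\eta$ be small. Then $\mathsf G_\omega$ is analytic in a strip $|\Im\omega|\le c_0/\eta$. For $0<\sy\le\sy'\le4\eta$ it satisfies
\[
|\mathsf G_\omega|\le C\mathsf g(\sy)\mathsf g(\sy'),\qquad
|\mathsf G_\omega|\le C\sqrt{\sy\sy'}\Bigl(\frac{\min(\sy,\e)}{\min(\sy',\e)}\Bigr)^{1/2},
\]
where $\mathsf g(\sy)=(\sy/(1+|\omega|\sy))^{1/2}$. The constants $c_0$ and $C$ are independent of $\eta$ and $\e$.
\end{lemma}

\begin{proof}
Measure a solution at $\sy$ by $|\psi|/\mathsf g+\mathsf g|\psi'|$, and let $\sy_0=\min(\e,1/|\omega|)$. On $[\sy_0,4\eta]$ the transfer matrices are uniformly bounded in these norms. To see this, compare with $\sy^{1/2\pm i\nu}$ where $|\omega|\sy\le1$, and with $e^{\pm i\omega\sy}$ where $|\omega|\sy\ge1$. By \eqref{U0}, the error in the potential has a bounded integral against $\mathsf g^2d\sy$ in both cases.

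Normalize $\psi_1$ and $\psi_2$ to have size one at $4\eta$. On $(0,\sy_0)$ their sizes are at most $C(\sy/\sy_0)^{3/2}$ and $C(\sy_0/\sy)^{3/2}$. If their Wronskian is bounded below, we get
\[
|\mathsf G_\omega|\le C\mathsf g(\sy)\mathsf g(\sy')\Bigl(\frac{\min(\sy,\sy_0)}{\min(\sy',\sy_0)}\Bigr)^{3/2},
\]
which implies both estimates.

At $\omega=0$ the Wronskian is proportional to the slope of $\psi_1$ on $\sy\ge2\eta$. For $\e\ll\sy\le\eta$, the function $\psi_1$ is asymptotic to a multiple of $\sy^{1/2}\cos(\nu\log(\sy/\e)+\mathrm{const})$. The limiting slope vanishes for just one value of $\nu\log(\eta/\e)$ modulo $\pi$. Since $\e^{i\nu}=1$, we avoid that value by fixing $\nu\log\eta$ modulo $2\pi$. The lower bound follows for $|\omega|\eta\le c_1$, with $c_1$ small.

For real $\omega$ with $|\omega|\eta\ge c_1$, the solution $\psi_1$ is real. The Wronskian is then comparable to $|\omega|^{-1/2}|\psi_1'+i\omega\psi_1|(4\eta)\asymp1$. Finally, adding an imaginary part of size $c_0/\eta$ to $\omega$ changes the normalized solutions by $O(c_0)$.
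\end{proof}

\begin{lemma}\label{interior}
Let $\eta$ be small and as in Lemma~\ref{resolvent}. For $f$ supported in $x\le\eta\ell/2$ there is a function $\phi^i$ on $x\le3R$, linear in $f$, with
\[
\cL\phi^i=f+\mathsf K\phi^i,\qquad\|\chi(x/R)\phi^i\|_{\cX^k}\le C|\log\e|\,\|f\|_{k+k_0}.
\]
Here $\mathsf K=O(\varrho^{-2})$ is independent of $f$ and supported in $x\ge\eta\ell/2$. If $f$ is also supported in $\cO$, then on the cells of $\cO$
\begin{equation}\label{gain}
[e^{\lambda_0x/2}\phi^i/\sw]_{k+1}\le C\|f\|_k,
\end{equation}
where $C$ is independent of $R$ once $\e$ is small.
\end{lemma}

\begin{proof}
Put $\mathsf m=\e^\sigma\ell^{\sigma+1/2}e^{\lambda_0t}$, evaluated at the time corresponding to $\sfs$. The function $\log\mathsf m$ is Lipschitz, uniformly in $\eta$ and $\e$, and
\begin{equation}\label{weights}
N^{1/2}r\sw\asymp\mathsf m\,\sy^{1/2}\sfb^{3/4}.
\end{equation}
On $\R\times(0,\infty)$ we solve
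\begin{equation}\label{model}
\Psi_{\sfs\sfs}-\Psi_{\sy\sy}+\chi(\sy/\eta)U\Psi=\tilde f:=\frac{N^{1/2}rf}{\pa_ts_+\,\pa_ts_-}.
\end{equation}
By \eqref{weights}, $[\sy^{3/2}\tilde f/\mathsf m]_k\le C\|f\|_k$. For real $k\ge0$ define
\[
|\Psi|_k=\sup_{\sy\le4\eta}\sy^{-1/2}\|\Psi(\cdot,\sy)/\mathsf m\|_{H^k_{\rm ul}(\R)},
\]
where ``ul'' stands for uniformly local.

Let $\mathsf G$ act by the Fourier transform in $\sfs$ and the kernel $\mathsf G_\omega$. Split a source into unit intervals of $\sfs$, and shift the contour by a fixed amount larger than the Lipschitz constant of $\log\mathsf m$. For small $\eta$ this is allowed by Lemma~\ref{resolvent}. The bounds of that lemma then become operator bounds on the weighted uniformly local spaces. The second bound and \eqref{U1} give
\[
|\mathsf G\tilde f|_k\le C|\log\e|\,\|f\|_k,\qquad
|\mathsf G(\chi(\sy/\eta)U_1\Psi)|_k\le C(\delta|\log\e|+\eta)\,|\Psi|_k.
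\]
Fix $\eta$ small. A Neumann series then solves
\begin{equation}\label{Neumann}
\Psi=\mathsf G\bigl(\tilde f-\chi(\sy/\eta)U_1\Psi\bigr),
\end{equation}
and hence \eqref{model}. Derivatives by $\sy\pa_\sy$ are recovered from \eqref{model}.

Suppose that $f$ is supported in $\cO$, so that $\sy\asymp\eta$ on its support. There $\mathsf g\le C\langle\omega\rangle^{-1/2}$, and the first bound of Lemma~\ref{resolvent} gives $|\mathsf G\tilde f|_{k+1/2}\le C\|f\|_k$. The Neumann series gives the same bound for $\Psi$. Now evaluate \eqref{Neumann} at $\sy\asymp\eta$. The first term gains a full derivative over $\tilde f$, and the second gains half a derivative over $\Psi$. Together with \eqref{model}, this gives $[\Psi/\mathsf m]_{k+1}\le C\|f\|_k$ on cells with $\sy\asymp\eta$.

For $\sy\ge2\eta$, the solution $\Psi$ is a function of $s_-$ alone. Extend it to $x\le3R$ as a constant along outgoing characteristics, so that $\Box\Psi=0$ there. Put $\phi^i=\Psi/(N^{1/2}r)$. By \eqref{Liouville}, $\cL\phi^i=f+\mathsf K\phi^i$ with $\mathsf K$ as stated.

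In the region of extension, $N/N_*=1+O(\e^\sigma)$. So the characteristic through $(t,x)$ left the center at a time $t_-$ with $\ell(t_-)\asymp\tau$ and $t_-=t-x+O(1)$, and $s_-$ has bounded derivatives on cells. Also $N^{1/2}r\asymp x^{\sigma+1/2}$. For small $\e$ these bounds are independent of $R$, and they give \eqref{gain}.

Near the center, \eqref{weights} gives $\phi^i=O(\sw\sfb^{-3/4})$. The flux $r^2N^2\phi^i_m$ is then of order $\sy^{3/2}$, and Remark~\ref{endpoint} gives the bound in $\cX^k$.
\end{proof}

\subsection{High frequencies}
Given $f$, let $\phi^e$ be as in Lemma~\ref{exterior}. Apply Lemma~\ref{interior} to the source $(1-\chi_1^2)f-[\cL,\chi_1]\phi^e$. For $R\ge R_0$ set
\[
\cG_1f=\chi_1\phi^e+\chi(x/R)\phi^i.
\]
Then $\cL\cG_1=1-\cR_1-\cR_2$, where
\[
-\cR_1f=\chi_1(q-q_\sharp)\phi^e+\chi(x/R)\mathsf K\phi^i,\qquad-\cR_2f=[\cL,\chi(x/R)]\phi^i.
\]
Both errors are supported in $\eta\ell/4\le x\le2R$. For every $f$,
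\begin{equation}\label{G1}
\|\cG_1f\|_{\cX^k}+\|\cR_1f\|_k+\|\cR_2f\|_k\le C|\log\e|\,\|f\|_{k+k_0}.
\end{equation}
If $f$ is supported in $\cO$, Lemma~\ref{exterior} and \eqref{gain} give
\begin{equation}\label{R12}
\|\cR_1f\|_{k+1}\le C\|f\|_k,\qquad\|\cR_2f\|_k\le Ce^{-\lambda_0R/2}\|f\|_k\le\tfrac18\|f\|_k.
\end{equation}
The last inequality fixes $R$.

\subsection{Bounded frequencies}
Let $f$ be supported in $\cO$. By Lemma~\ref{waves}(ii), solve
\[
\cB\varphi_1=A^{-1}(x/\e)^\sigma f,
\]
and let $\zeta_1\in\cT_{\lambda_0}$ be the trace of $\varphi_1$. Let $v$ be given by Proposition~\ref{surj} for $\zeta_1$. Lemma~\ref{waves}(i) then provides a homogeneous solution $\varphi_2$ with trace $\alpha Zv-\zeta_1$. The sum $\varphi=\varphi_1+\varphi_2$ has trace $\alpha Zv$, which vanishes at $t=0$. Hence $\varphi=O(\tau^\sigma e^{\lambda_0(t-3x/4)})$. With $z=x/(\e\ell)$, put
\[
\cG_2f=-\chi_\e\,v\,zQ'(z)+(1-\chi_\e)\chi(2\e x)A(\e/x)^\sigma\varphi.
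\]

We estimate the error as in Lemma~\ref{residual}. The function $-zQ'(z)=\pa_\theta Q(x/(\e e^\theta))$ solves the static linearized equation in the core. Time derivatives there carry the factor $\varrho^2/\tau^2\le C\e$. On $x\asymp\sqrt\e\,\ell$, both expressions equal
\[
A(\e/x)^\sigma\Re(\alpha Zv\,x^{-i\nu})+O(\e^{\sigma/2}\sw).
\]
On $\sqrt\e\,\ell\le x\le1/\e$, the coefficients of $\cF'(u_0)$ are those in \eqref{B} up to a relative error $O(\e^{\sigma/2})$. Finally, $\cL-\cF'(u_0)$ is $O(\delta)$ from $\cX$ to $\cY$, by Lemma~\ref{residual}. Thus
\begin{equation}\label{G2}
\|\cG_2f\|_{\cX^k}\le C\|f\|_{k+k_0},\qquad\|f-\cL\cG_2f\|_k\le C\delta\|f\|_{k+k_0}.
\end{equation}

\subsection{Completion of the proof}
For $f$ supported in $\cO$, define
\[
f_1=S_\Theta\cR_1f,\qquad f_2=f_1-\cL\cG_2f_1,\qquad\cG_3f=\cG_1f+\cG_2f_1+\cG_1f_2.
\]
For large $\Theta$ the function $f_1$ is supported in $\cO$. We have $\cL\cG_3=1-\cR_3$, where
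\[
\cR_3f=(1-S_\Theta)\cR_1f+\cR_2f+(\cR_1+\cR_2)f_2
\]
is again supported in $\cO$. By \eqref{smoothing} and \eqref{G1}--\eqref{G2},
\[
\|\cR_3f\|_k\le\bigl(C\Theta^{-1}+\tfrac18+C_\Theta\,\delta|\log\e|\bigr)\|f\|_k.
\]
Choose $\Theta$ large and then $\e$ small. Restoring the term that we did not display, we have $\|\cR_3f\|_1\le\frac12\|f\|_1$ and
\[
\|\cR_3f\|_k\le\tfrac12\|f\|_k+|\log\e|^C\|\phi\|_{\cX^{k+k_0}}\|f\|_1.
\]
The Neumann series for $(1-\cR_3)^{-1}$ therefore converges in every norm in use, and its sum satisfies an estimate of the same form. The operator
\[
\cG=\cG_1+\cG_3(1-\cR_3)^{-1}(\cR_1+\cR_2)
\]
is a right inverse of $\cL$ with the stated bound.\qed

\end{document}
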